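\documentclass[11pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}\newcommand{\bu}{\bar u}\newcommand{\bW}{\overline W}
\newcommand{\CA}{\mathcal A}\newcommand{\CG}{\mathcal G}\newcommand{\CI}{\mathcal I}
\newcommand{\CJ}{\mathcal J}\newcommand{\CL}{\mathcal L}\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}\newcommand{\CS}{\mathcal S}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}

\title{\textbf{Lattice KPZ equations outside the KPZ class}}
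\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the stationary scaling limits of a family of nearest neighbor growth models $\dd h_x=V'(h_{x+1}-h_x)\dd t+\dd B_x$ and of their partially asymmetric versions. These models have smooth coefficients, additive Gaussian noise, independent slopes with exponential tails, and a growth velocity of nonzero curvature. Nonetheless they are not in the KPZ universality class.

For $V(u)=\sqrt{1+u^2}\,(2-\cos u^2)$, the interface with velocity $\theta\in(0,1)$ has an explicit Gaussian limit with growth exponent $1/(3-\theta)$. Its weakly asymmetric version converges to the KPZ equation for $\theta<1/3$, but not for $\theta>1/3$. In particular, weak KPZ universality does not imply strong KPZ universality.

For borderline potentials the model has exactly the KPZ exponents, and it converges to a non-Gaussian fixed point which depends on the asymmetry and is not the KPZ fixed point.
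\end{abstract}

\tableofcontents

\section{Introduction}

One of the simplest lattice versions of the Kardar--Parisi--Zhang (KPZ) equation~\cite{KPZ} is the system of interacting Brownian motions
\begin{equation}\label{eq:model}
 \dd h_x=\big(pV'(h_{x+1}-h_x)-qV'(h_x-h_{x-1})\big)\dd t+\dd B_x,\qquad x\in\Z,
\end{equation}
where the $B_x$ are independent, $p+q=1$, and $\gamma=p-q\in(0,1]$ is the asymmetry. The slopes $u_x=h_x-h_{x-1}$ have product invariant measures with marginals proportional to $e^{\theta u-V(u)}\dd u$, under which the interface grows with velocity $\gamma\theta$. If $\chi$ and $m_3$ are the second and third centered moments of the marginal, then the second derivative of the velocity with respect to the mean slope is $-\gamma m_3/\chi^3$.

When this curvature does not vanish, two conjectures apply. The \emph{strong KPZ universality conjecture} predicts that for fixed $\gamma$ the height converges under the 1:2:3 scaling to the KPZ fixed point, so that its fluctuations are of order $t^{1/3}$. The \emph{weak} conjecture predicts that for $\gamma=N^{-1/2}$ the KPZ equation appears on the length scale $N$ and the time scale $N^2$. These conjectures motivate Gubinelli and Perkowski's analysis~\cite{GP17} of the KPZ equation and its discretizations, which is our starting point. Diehl, Gubinelli and Perkowski~\cite{DGP} formulate both of them for~\eqref{eq:model}.

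There is much evidence in their favor. Hairer's solution theory~\cite{Hai} and the energy solutions of~\cite{GJ14,GuJ,GP18} led to proofs of weak universality for many models, see for example~\cite{HQ,GP17}. For~\eqref{eq:model} this was done in~\cite{DGP} when $V$ is a bounded perturbation of a uniformly convex potential. The KPZ fixed point was constructed in~\cite{MQR}, and it is the large scale limit of the KPZ equation~\cite{QS,Vir}. For $\gamma=1$ and $V(u)=e^{-u}$ the system~\eqref{eq:model} is the solvable O'Connell--Yor polymer~\cite{OY}, and Landon, Noack and Sosoe~\cite{LNS} proved the exponent $1/3$ for a class of convex potentials around it. Ko{\l}odziejek, Sorensen and Zeng~\cite{KSZ} recently obtained this exponent for a large family of lattice recursions, and their introduction reports on new preprints about universality in first and last passage percolation.

Several ways of leaving the KPZ class are also known. One can use heavy tailed noise~\cite{Zha}, or long jumps, which produce fractional Ornstein--Uhlenbeck and fractional Burgers equations~\cite{GJ18}. With several conservation laws, fractional operators arise from short range dynamics~\cite{JKO,BGJ}. Closest to our question is Example~4.11 of~\cite{KSZ}, a non-monotone lattice recursion with nonzero curvature whose variance grows linearly.

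The aim of this paper is to show that both conjectures fail within the class~\eqref{eq:model}, and to identify the limits that appear instead. The results are stated in Section~\ref{sec:results}. Our main example is the analytic potential
\begin{equation}\label{eq:example}
 V(u)=\sqrt{1+u^2}\,(2-\cos u^2),\qquad \theta\in(0,1),
\end{equation}
for which $m_3\neq0$ outside a discrete set of $\theta$. For every fixed $\gamma$ the height converges to a Gaussian field, and along the characteristics its fluctuations have the size
\[
 \big(t\,(\log t)^{1+\theta/2}\big)^{1/(3-\theta)}.
\]
So a single model realizes every growth exponent in $(1/3,1/2)$, depending on the slope of the substrate. In the weakly asymmetric scaling the model converges to the KPZ equation if $\theta<1/3$, and it does not if $\theta>1/3$. For a borderline choice of potential the KPZ exponents are correct, but the limit belongs to a line of non-Gaussian 1:2:3 invariant fixed points, none of which is the KPZ fixed point.

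The mechanism is simple. For~\eqref{eq:example}, a slope that has fallen into a well near $u\gg1$ stays there for a time of roughly $e^{2u}$, and such slopes have a density of roughly $e^{-(1-\theta)u}$. Thus a fraction $t^{-\alpha}$ of the sites is frozen for a time $t$, where $\alpha=(1-\theta)/2$. These sites do not block the current, they only store slope. Since fluctuations travel with a nonzero speed $v$, slope that was stored for a time $t$ reappears at distance $vt$ from the wave it came from. In the moving frame this looks like the jumps of a stable process of index $1+\alpha$, which dominates the nonlinearity if $1+\alpha<3/2$. For linear transport with prescribed traps this effect is familiar from mobile--immobile models~\cite{SBMB}. Here the interface creates its own traps, and the work lies in controlling the nonlinearity.

The usual proof of the second order Boltzmann--Gibbs principle~\cite{GJ14,DGP} needs a spectral gap, which our models do not have even on a single site. In Section~\ref{sec:onesite} we find a substitute: Hardy's inequality gives a uniform bound once we average over each well. Section~\ref{sec:additive} combines this with the block averaging of~\cite{GJ14,GJS} to obtain a replacement lemma. There we also show that the traps damp the quadratic current, which is needed to reach the threshold $\alpha=1/2$.

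In Section~\ref{sec:convergence} we add an explicit corrector to the height function, which makes the stable generator appear, and we pass to the limit. Section~\ref{sec:limit} treats the limit equation. Its uniqueness proof adapts the Fock space arguments of~\cite{GP20,GPP}, which are related to the graded sector condition of~\cite{SVY}.

Let us be clear about the scope of these results. They concern stationary solutions and finite dimensional distributions. Our potentials have wells of unbounded depth, so we do not contradict strong universality for convex potentials or under the assumptions of~\cite{DGP}. Nor do we prove convergence to the KPZ fixed point for $\alpha>1/2$, where we expect it. What we show is that a correct form of either conjecture needs a quantitative hypothesis on local relaxation, and that the two conjectures need different ones.

\section{The model and its scaling limits}\label{sec:results}

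\subsection{Notation and conventions}

We write $a\lesssim b$ if $a\le Kb$ for a constant $K$, we write $a\simeq b$ if $a\lesssim b\lesssim a$, and $a\sim b$ if $a/b\to1$. Constants may depend on $V$, $\theta$, on test functions, and on $\gamma$ when it is fixed. We set $\la u\ra=\sqrt{1+u^2}$ and $X_{s,t}=X_t-X_s$. Norms and scalar products without index are those of $L^2$.

\begin{assumption}[V]
The potential $V$ is smooth, and outside a compact set
\[
 V(u)=\la u\ra\,(1+c-c\cos u^2)+b\log\la u\ra
\]
for some $c>0$ and $b\in\R$. Moreover, $\theta\in(0,1)$ and $\alpha:=(1-\theta)/(2c)<1$.
\end{assumption}

We make this assumption throughout. Let $\mu(\dd u)=e^{-U(u)}\dd u$ be the probability measure with $U=V-\theta u+\mathrm{const}$. We write $E$ for the expectation under $\mu$ or $\mu^{\otimes\Z}$, and
\[
 \rho=Eu,\qquad \bu=u-\rho,\qquad \chi=E\bu^2,\qquad m_3=E\bu^3,\qquad W=U',\qquad v=\gamma/\chi .
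\]
The adjoint of $\partial_u$ in $L^2(\mu)$ is $\delta\psi=-\psi'+W\psi$. Note that $W=\delta1$ has all moments and that $\la\delta\psi,\bu\ra=E\psi$. We set
\[
 \CL=-\delta\partial_u,\qquad P_t=e^{t\CL},\qquad C(t)=\la\bu,P_t\bu\ra .
\]
Lemma~\ref{lem:slow} will show that for some $K_0>0$
\begin{equation}\label{eq:C}
 C(t)\sim K_0\,t^{-\alpha}(\log t)^{3/2-\alpha-b},\qquad t\to\infty.
\end{equation}

With $W_x=W(u_x)$, $\partial_x=\partial/\partial u_x$ and $\nabla_x=\partial_x-\partial_{x+1}$, the generator of the slopes is $L=L_S+L_A$, where
\[
 L_S=-\frac12\sum_x\nabla_x^*\nabla_x,\qquad L_A=\frac\gamma2\sum_x(W_{x+1}-W_{x-1})\partial_x .
\]
On $\Z/M\Z$ the operator $L_A$ is antisymmetric under $\mu^{\otimes M}$, and there is a stationary solution with this marginal. (To exclude explosions, multiply $L_A$ by a cutoff of $\sum_xU(u_x)$, which it conserves, and remove the cutoff using the integrability of the drift.) Reversing time changes $\gamma$ to $-\gamma$, and so does the reflection $u_x\mapsto u_{-x}$. The laws of $(u,B)$ are tight as $M\to\infty$. By a \emph{stationary solution} of~\eqref{eq:model} we mean any limit point, with $h_0(0)=0$.

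\subsection{Energy solutions}

Given $\nu,\kappa\ge0$ we define
\[
 \CJ f(y)=\int_0^\infty f(y+r)r^{-\alpha}\dd r,\qquad \CG=\nu\partial^2+\kappa\CJ\partial^2,\qquad
 \CQ(\varphi)=2\nu\|\varphi'\|^2+2\kappa\la\varphi',\CJ\varphi'\ra .
\]
The operator $\CJ\partial^2$ has the symbol $\Gamma(1-\alpha)(-ik)^{1+\alpha}$. It generates a centered, spectrally positive stable process $S$ of index $1+\alpha$. Our limit equation is
\begin{equation}\label{eq:limit}
 \partial_tH=\CG^*H+\lambda\big((\partial_yH)^2-\infty\big)+\xi,
\end{equation}
where $\xi$ is Gaussian, white in time, with spatial covariance $2\nu+\kappa(\CJ+\CJ^*)$. For $\kappa=0$ this is the KPZ equation. Following~\cite{GJ14,GuJ} we formulate it in terms of $Y=\partial_yH$.

\begin{definition}\label{def:energy}
Let $Y_t$ be a white noise on $\R$ for each $t\ge0$, with $t\mapsto Y_t(\varphi)$ mean square continuous. Define by double Wiener integrals
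\[
 \CA^\varepsilon_t(f)=\int_0^t\iint f(y)\,\varepsilon^{-1}\mathbf 1_{0<y'-y<\varepsilon}\,Y_s(\dd y)Y_s(\dd y')\,\dd s .
\]
We call $Y$ an \emph{energy solution} if the following holds for all $f,\varphi\in C_c^\infty(\R)$.
\begin{enumerate}
\item If $\lambda\ne0$, there is a process $\CA(f)$ with $\CA_0(f)=0$ and $\E|\CA_{s,t}(f)-\CA^\varepsilon_{s,t}(f)|^2\lesssim\varepsilon^{1/2}|t-s|$ for $\varepsilon,|t-s|\le1$.
\item The process $Y_{0,t}(\varphi)-\int_0^tY_s(\CG\varphi)\dd s+\lambda\CA_t(\varphi')$ is a Brownian motion with variance $t\CQ(\varphi)$ in the filtration of $Y$.
\item Each time reversal $(Y_{t_0-t})_{t\le t_0}$ satisfies 2 with $(\CG^*,-\lambda)$ in place of $(\CG,\lambda)$.
\end{enumerate}
Let $\varphi$ be smooth, equal to $1$ near $-\infty$ and to $0$ near $+\infty$, and let $\varphi^R=\varphi(\cdot/R)$. The \emph{height function} of $Y$ is the $L^2$ limit
\begin{equation}\label{eq:HfromY}
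 H_t(y)=\lim_{R\to\infty}\big\{Y_t(\mathbf 1_{(-\infty,y]}-\varphi^R)-Y_0(\mathbf 1_{(-\infty,0]}-\varphi^R)\big\}.
\end{equation}
\end{definition}

\subsection{Main results}

We observe the interface on a length scale $N\to\infty$ and a time scale $T=T_N$. With $\bar h_x(s)=h_x(s)-\rho x-\gamma\theta s$, let
\[
 H^N_t(y)=(\chi N)^{-1/2}\,\bar h_{\lfloor Ny-vTt\rfloor}(Tt).
\]
The window of observation needs the time $\tau=N/v$ to pass a fixed site. We set
\[
 \nu_N=\frac{T}{2\chi N^2},\qquad \kappa_N=\frac{T\,C(\tau)}{\chi\tau},\qquad \lambda_N=-\frac{m_3\gamma T}{2\chi^{5/2}N^{3/2}} .
\]

\begin{assumption}[S]
One of the following holds. The last column follows from~\eqref{eq:C}.
\[
\begin{array}{lllll}
 &&&&(\nu,\kappa,\lambda)=\lim(\nu_N,\kappa_N,\lambda_N)\\[2pt]
 \mathrm{(i)}&\gamma\text{ fixed},&\alpha<1/2,&T=\chi\tau/C(\tau),&(0,1,0)\\
 \mathrm{(ii)}&\gamma\text{ fixed},&\alpha=1/2,\ b=1,&T=N^{3/2},&\chi^{-5/2}(0,\,K_0\gamma^{3/2},\,-m_3\gamma/2)\\
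 \mathrm{(iii)}&\gamma=N^{-1/2},&\alpha<1/3,&T=\chi\tau/C(\tau),&(0,1,0)\\
 \mathrm{(iv)}&\gamma=N^{-1/2},&\alpha>1/3,&T=N^2,&(1/(2\chi),\,0,\,-m_3\chi^{-5/2}/2)
\end{array}
\]
\end{assumption}

\begin{theorem}\label{thm:main}
Under Assumptions (V) and (S), equation~\eqref{eq:limit} has an energy solution, which is unique in law. The limit~\eqref{eq:HfromY} exists, and $H^N$ converges to $H$ in finite dimensional distributions.
\end{theorem}

\begin{corollary}[Gaussian limits]\label{cor:gauss}
In the cases (i) and (iii) the limit is the centered Gaussian field with $H_0(0)=0$ and
\[
 \E|H_t(y)-H_s(y')|^2=\E|y-y'-S_{t-s}|,\qquad s\le t .
\]
In particular $t\mapsto H_t(0)$ is a fractional Brownian motion with Hurst index $1/(2+2\alpha)>1/3$.
\end{corollary}

\begin{corollary}[A line of 1:2:3 fixed points]\label{cor:line}
In case (ii) we have $\mathrm{Var}\,h_{\lfloor-vt\rfloor}(t)\simeq t^{2/3}$ for large $t$, and $a^{-1}H_{a^3t}(a^2y)$ has the law of $H$ for all $a>0$. The field $H$ is not a stationary KPZ fixed point, for any choice of parameters and of moving frame. If $m_3\ne0$, then $H$ is not Gaussian, and the limits for different $\gamma$ are different, even up to a linear change of time.
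\end{corollary}

\begin{corollary}[Weak asymmetry]\label{cor:weak}
Let $\gamma=N^{-1/2}$, $T=N^2$ and $m_3\neq0$. If $\alpha>1/3$, then $\partial_yH$ is the derivative of the stationary Cole--Hopf solution of the KPZ equation. If $\alpha<1/3$, then $H^N$ does not converge to any field that is continuous in probability.
\end{corollary}

\begin{remark}
The potential~\eqref{eq:example} has $c=1$ and $b=0$. The function $\theta\mapsto m_3$ is analytic on $(-1,1)$, and it is not identically zero because $\mu$ is not Gaussian. So its zeros are isolated. In general, adding $\varepsilon g$ to $V$ changes $m_3$ by $-\varepsilon\,\mathrm{Cov}(g,\bu^3-3\chi\bu)+o(\varepsilon)$. Hence in each of the four cases we can achieve $m_3\ne0$ by modifying $V$ on a compact set.
\end{remark}

\section{The one-site dynamics}\label{sec:onesite}

Fix a large $k_0$. A \emph{cell} is a connected component $I$ of $\{(2k-1)\pi\le u^2<(2k+1)\pi\}$ with $k\ge k_0$. It extends from one barrier of $V$ to the next and has length $|I|\simeq1/|u|$ for $u\in I$. The cells cover the complement of a bounded interval $I_0$. Laplace's method in the variable $u^2$ gives, for $u\in I$ and $u\to+\infty$,
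\begin{equation}\label{eq:laplace}
 \mu(I)\sim K_1|I|\,u^{-b-1/2}e^{-(1-\theta)u},\qquad \int_Ie^{U}\sim K_2|I|\,u^{b-1/2}e^{(1-\theta+2c)u}.
\end{equation}
For $u\to-\infty$ we have to replace $(u,\theta)$ by $(|u|,-\theta)$.

The first lemma describes the slow motion between the wells. Its proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:slow}
The asymptotics~\eqref{eq:C} hold. Moreover, as $T\to\infty$, every centered $f$ of polynomial growth can be written as
\begin{equation}\label{eq:split}
 f=\zeta+\delta\psi,\qquad T\|\zeta\|^2+\|\psi\|^2\le T^{1-\alpha+o(1)}.
\end{equation}
\end{lemma}

We turn to the fast motion inside the wells. Let $\Pi\psi$ be equal to $\psi$ on $I_0$, and on each cell equal to the $\mu$-average of $\psi$ over that cell. Let $\CI\psi=0$ on $I_0$, and on a cell $I$ let
\[
 \CI\psi(u)=-e^{U(u)}\int_{\inf I}^u(\psi-\Pi\psi)\dd\mu=e^{U(u)}\int_u^{\sup I}(\psi-\Pi\psi)\dd\mu .
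\]
Then $\CI\psi$ vanishes at the endpoints of the cells, and
\begin{equation}\label{eq:PiI}
 \psi=\Pi\psi+\delta\CI\psi .
\end{equation}
We define $\|\psi\|_\sharp=\|\Pi|\psi|\|$, so that $|E\psi|\le\|\Pi\psi\|\le\|\psi\|_\sharp$. For centered $f\in L^2$ let $\delta^{-1}f=e^{U}\int_u^\infty f\dd\mu$. If $\psi,\delta\psi\in L^2$, then $\psi=\delta^{-1}\delta\psi$, because the kernel of $\delta$ is spanned by $e^U\notin L^1(\mu)$. A spectral gap would mean that $\delta^{-1}$ is bounded on $L^2$. This is false, but it becomes true in the weaker norm.

\begin{lemma}\label{lem:wells}
We have $\|\delta^{-1}f\|_\sharp\lesssim\|f\|$. If $k_0$ is large enough, then
\begin{equation}\label{eq:contract}
 \|W\|\,\|\CI\psi\|\le\tfrac12\|\psi\|,\qquad \|W\|\,\|\CI\psi\|_\sharp\le\tfrac12\|\psi\|_\sharp .
\end{equation}
For every $\varepsilon>0$ there is $K_\varepsilon$ with $\|\CI\psi\|\le\varepsilon\|\psi\|+K_\varepsilon\|\delta\psi\|$.
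\end{lemma}

\begin{proof}
On bounded sets we have $|\delta^{-1}f|\lesssim\|f\|$. Let $u\in I\subset\R_+$ and $\eta=\mu([u,\infty))$. By~\eqref{eq:laplace} we have $\mu(I)\simeq|I|\eta$ and $\mu([\inf I,\infty))\le K\eta$. Regarding $f$ as a function of $\eta\in(0,1)$, extended by zero, we get
\[
 \Pi|\delta^{-1}f|(u)\le\frac{|I|}{\mu(I)}\int_{\inf I}^\infty|f|\dd\mu\lesssim\frac1\eta\int_0^{K\eta}|f|.
\]
The negative cells are treated in the same way, and the first claim follows from Hardy's inequality.

On a cell, $U$ differs from $\mathrm{const}+c|\inf I|(1-\cos u^2)$ by $O(1)$. So up to a constant factor $e^{-U}$ increases from either endpoint to the bottom of the well. Integrating from the endpoint on the same side as $u$, the Cauchy--Schwarz inequality gives $|\CI\psi(u)|^2e^{-U(u)}\lesssim|I|\,\|\psi\mathbf 1_I\|^2$, and therefore $\|\mathbf 1_I\CI\psi\|\lesssim|I|\,\|\psi\mathbf 1_I\|$. The definition of $\CI$ also gives $\Pi|\CI\psi|\le2|I|\,\Pi|\psi|$ on $I$. Since $|I|\to0$, we obtain~\eqref{eq:contract}. For the last claim we use in addition that $|\psi|\lesssim\|\delta\psi\|$ on bounded sets.
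\end{proof}

\section{Additive functionals}\label{sec:additive}

In this section $T\ge2$ is arbitrary. For a time dependent function $F_s$ of the slopes we define
\[
 [F]=[F]_T=T^{-1/2}\sup_{0\le t'-t\le T}\Big\|\int_t^{t'}F_s(u(s))\dd s\Big\|_{L^2(\mathbb P)} .
\]
In estimates for $[\,\cdot\,]$ all objects may depend on $s$, and the right hand side is understood with a supremum over $s$. We prove them for finite sums of local functions, and they extend to sums that converge in $L^2$. Each estimate has a mirror image in which left and right are exchanged.

\subsection{Preliminary estimates}

We write $F=\operatorname{div}J$ if $E[Fg]=\sum_xE[J_x\nabla_xg]$ for all smooth local $g$ of compact support, and $\|J\|^2=\sum_x\|J_x\|^2$. If $F$ depends neither on $u_y$ nor on $u_z$, $y<z$, then
\begin{equation}\label{eq:move}
 F\cdot(W_y-W_z)=(\partial_y-\partial_z)^*F=\sum_{y\le x<z}\nabla_x^*F .
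\end{equation}

\begin{lemma}\label{lem:basic}
If $F$, $\operatorname{div}J$, $\partial_sf$, $L_Sf$ and $L_Af$ are in $L^2$ and $f$ is smooth, then
\[
 [F]\le T^{1/2}\|F\|,\qquad[\operatorname{div}J]\lesssim\|J\|,\qquad[(\partial_s+L_A)f]\lesssim T^{-1/2}\|f\|+\|\nabla f\| .
\]
\end{lemma}

\begin{proof}
The first bound follows from stationarity. The second is the Kipnis--Varadhan inequality~\cite{KLO}, whose proof we recall. On $\Z/M\Z$, add It\^o's formulas for a time dependent $g\in C_c^\infty$ along the process and along its time reversal. This writes $2\int L_Sg\,\dd s$ as a sum of two martingales, so that $\|\int L_Sg\,\dd s\|^2\lesssim\int\|\nabla g\|^2\dd s$. Since $C_c^\infty$ is a core for $L_S$, we may take $g=(\varepsilon-L_S)^{-1}\operatorname{div}J$. It satisfies $\varepsilon\|g\|^2+\|\nabla g\|^2\lesssim\|J\|^2$, and we let $\varepsilon\to0$. The bound does not depend on $M$, and it passes to the limit because the fixed time marginals do not depend on $M$ either. The third bound follows from It\^o's formula and the second, since $L_Sf=-\frac12\operatorname{div}\nabla f$.
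\end{proof}

Let $\bW^m_x=m^{-1}\sum_{j=1}^mW_{x+j}$ and $\bW^{-m}_x=m^{-1}\sum_{j=1}^mW_{x-j}$.

\begin{lemma}\label{lem:spread}
(a) Let the $M_x$ be pairwise orthogonal, with $M_x$ depending only on $(u_y)_{y\le x}$. Then, with $\|M\|^2=\sum_x\|M_x\|^2$,
\[
 \Big[\sum_xM_x(W_{x+1}-\bW^m_x)\Big]^2\lesssim m\|M\|^2,\qquad\Big[\sum_xM_x\bW^m_x\Big]^2\lesssim\frac Tm\|M\|^2 .
\]
In particular $[\sum_xM_xW_{x+1}]^2\lesssim T^{1/2}\|M\|^2$.

(b) Let $\emptyset\ne A\subset\{-j,\dots,0\}$, and let $M_x$ be a product of centered functions of the single variables $u_y$, $y\in x+A$. Then, uniformly in $j$ and $m$,
\[
 \Big[\sum_xW_{x-j-1}M_x\bW^m_x\Big]^2\lesssim(\log T)^2\|M\|^2 .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:move}, the first sum in (a) is $\operatorname{div}J$ for $J_y=\sum_{0<y-x<m}(1-\frac{y-x}m)M_x$, and $\|J\|^2\le m\|M\|^2$. The products $M_xW_y$ with $x<y$ are orthogonal, so the second sum has squared norm $\|W\|^2\|M\|^2/m$. For the last claim take $m\simeq T^{1/2}$.

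For (b) let $F_{\ell,m}=\sum_x\bW^{-\ell}_{x-j}M_x\bW^m_x$. Part (a), applied to $\bW^{-\ell}_{x-j}M_x$, and its mirror image give
\[
 [F_{\ell,m}-F_{\ell,m'}]^2\lesssim\frac{m\vee m'}\ell\|M\|^2,\qquad[F_{\ell,m}-F_{\ell',m}]^2\lesssim\frac{\ell\vee\ell'}m\|M\|^2 .
\]
We pass from $F_{1,m}$ to $F_{m,m}$, and then double the two indices alternately until both exceed $T^{1/2}$. This takes $O(\log T)$ steps, each of which costs $O(\|M\|)$. At the end $[F_{\ell,m}]^2\lesssim T\|M\|^2/(\ell m)\le\|M\|^2$.
\end{proof}

\subsection{A replacement lemma without spectral gap}

In our applications $\psi$ will be concentrated on the barriers, so that $\|\psi\|_\sharp$ is much smaller than $\|\psi\|$. The point of the next lemma is that only the small norm is multiplied by a power of $T$.

\begin{lemma}\label{lem:replace}
Let $\psi_x,\delta\psi_x\in L^2(\mu)$ with $E\psi_x=0$, and let $F_x$ depend only on $(u_y)_{y>x}$. Then
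\begin{align}
 \Big[\sum_x\delta\psi_x(u_x)F_x\Big]^2&\lesssim\sum_x\|F_x\|^2\big(\|\psi_x\|^2+T^{1/2}\|\psi_x\|_\sharp^2\big),\label{eq:rep1}\\
 \Big[\sum_x\delta\psi_x(u_x)\bW^m_x\Big]^2&\lesssim\sum_x\big(m^{-1}\|\psi_x\|^2+(\log T)^2\|\psi_x\|_\sharp^2\big).\label{eq:rep2}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi^j_x=\CI^j\psi_x$, evaluated at $u_x$, and let $w^j_x=W_{x-1}\cdots W_{x-j}$, with $w_x^0=1$. By~\eqref{eq:PiI},
\[
 w^j_x\,\delta\psi^j_x\,F_x=(\partial_x-\partial_{x-j-1})^*(w^j_x\psi^j_xF_x)+w^{j+1}_x\,\Pi\psi^j_x\,F_x+w^{j+1}_x\,\delta\psi^{j+1}_x\,F_x .
\]
Since $\|\delta\psi^{j+1}_x\|\le\|\psi^j_x\|$, the last term tends to zero in $L^2$ as $j\to\infty$ by~\eqref{eq:contract}. So $\sum_x\delta\psi_xF_x$ is the sum over $j\ge0$ and $x$ of the first two terms.

For fixed $j$, the first terms sum up to $\operatorname{div}J$ with
\[
 \|J\|^2\le(j+1)^24^{-j}\sum_x\|F_x\|^2\|\psi_x\|^2,
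\]
because each term uses $j+1$ bonds and each bond is used by $j+1$ terms. The second terms sum up to $\sum_xW_{x-j-1}M_x$ with $M_x=w^j_x\,\Pi\psi^j_x\,F_x$, and $\|M_x\|\le2^{-j}\|F_x\|\|\psi_x\|_\sharp$. The function $M_x$ depends only on $(u_y)_{y\ge x-j}$ and is centered in $u_{x-j}$; for $j=0$ this is where we use $E\psi_x=0$. So the $M_x$ are orthogonal, and the mirror image of Lemma~\ref{lem:spread}(a) gives~\eqref{eq:rep1}. If $F_x=\bW^m_x$, we split $\Pi\psi^j_x$ into its centered part and its mean, which vanishes for $j=0$. Lemma~\ref{lem:spread}(b) applies to both parts and gives~\eqref{eq:rep2}.
\end{proof}

\subsection{Damping of the quadratic current}

Let $g_x(s)$ be deterministic coefficients with $\sum_x(g_x^2+N^2\dot g_x^2)\lesssim N$, and let
\[
 Q_m=\sum_xg_xW_x\bW^m_x .
\]
Lemma~\ref{lem:spread} gives
\begin{equation}\label{eq:Qplain}
 [Q_1-Q_m]^2\lesssim Nm,\qquad[Q_m]^2\lesssim NT/m .
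\end{equation}
The first bound corresponds to a relaxation time $m^2$ on the scale $m$. We now use the traps to improve this to $m^{1+\alpha}$. The idea is that a trap is a static observer: while it lives, the time integral of the current that flows past it is a boundary term.

\begin{lemma}\label{lem:damping}
Let $\gamma$ be fixed, let $m\le N$ be even, and let $N\le T\le N^2$. Then
\[
 [Q_m-Q_{2m}]^2\lesssim\frac N{C(m)}\Big(1+\min\Big\{(\log T)^2,\frac{T^{1/2}}m\Big\}\Big)+\frac{Tm}N .
\]
\end{lemma}

\begin{proof}
Write $D_x=\bW^m_x-\bW^{2m}_x=\sum_jk(j)W_{x+j}$, and set
\[
 a(j)=-\frac2\gamma\sum_{i<j,\ j-i\text{ odd}}k(i),\qquad G_x=\sum_ja(j)\bu_{x+j}.
\]
Since $m$ is even, $a$ is supported in $\{2,\dots,2m-1\}$. We have $|a|\lesssim1$, $|a(j+1)-a(j)|\lesssim1/m$, $\|G_x\|^2\lesssim m$, and $L_AG_x=D_x$.

Let $\psi=m(P_m\bu)'$, $\zeta=\delta\psi=-m\CL P_m\bu$, and $\varkappa=E\psi=-mC'(m)$. The function $C$ is completely monotone and regularly varying of index $-\alpha$, so $\varkappa\simeq C(m)$ by the monotone density theorem~\cite{BGT}. The spectral theorem and Lemma~\ref{lem:wells} give
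\[
 \|\zeta\|^2+m\|\zeta'\|^2+m^{-1}\|\psi\|^2+\|\psi\|_\sharp^2\lesssim C(m).
\]
Since $\zeta-\delta(\psi-\varkappa)=\varkappa W$, we have
\begin{equation}\label{eq:three}
 \varkappa(Q_m-Q_{2m})=\sum_x\zeta(u_x)F_x-\sum_x\delta(\psi-\varkappa)(u_x)F_x-\varkappa\sum_x\dot g_xW_xG_x,
\end{equation}
where $F_x=g_xD_x+\dot g_xG_x$.

For the first sum let $f=\sum_xg_x\zeta(u_x)G_x$. Then
\[
 (\partial_s+L_A)f=\sum_x\zeta(u_x)F_x+\frac\gamma2\sum_xg_x\zeta'(u_x)G_x(W_{x+1}-W_{x-1}).
\]
Since $G_x$ does not depend on $u_{x\pm1}$, the last sum is by~\eqref{eq:move} of the form $\operatorname{div}J$ with $\|J\|^2\lesssim Nm\|\zeta'\|^2$. Since $\zeta$ is centered, we also have $\|f\|^2\lesssim Nm\|\zeta\|^2$ and $\|\nabla f\|^2\lesssim N(m\|\zeta'\|^2+\|\zeta\|^2/m)$. So Lemma~\ref{lem:basic} gives $[\sum_x\zeta(u_x)F_x]^2\lesssim NC(m)$.

In the second sum of~\eqref{eq:three} we apply the better of~\eqref{eq:rep1} and~\eqref{eq:rep2} to the part with $g_xD_x$. It contributes $NC(m)(1+\min\{(\log T)^2,T^{1/2}/m\})$ to $[\,\cdot\,]^2$. By~\eqref{eq:rep1}, the part with $\dot g_xG_x$ contributes $(m/N)(m+T^{1/2})C(m)\lesssim NC(m)$. The third sum consists of orthogonal terms and contributes $\varkappa^2Tm/N$. It remains to divide by $\varkappa^2$.
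\end{proof}

\section{Convergence of the height function}\label{sec:convergence}

From now on we work under Assumption (S). In all four cases we have $N\lesssim\tau\lesssim N^{3/2}$, and for some $\iota>0$
\begin{equation}\label{eq:scales}
 \tau=o(T),\qquad T\le\tau^{1+\alpha+o(1)},\qquad T^2\lesssim N\tau^2,\qquad\kappa_NT^{1/2}\lesssim N^{1-\iota}.
\end{equation}
Fix a smooth $\varphi$ with $\varphi'\in C_c^\infty$. At time $s$ we write $y_x=(x+vs)/N$, $\varphi_x=\varphi(y_x)$, $\varphi'_x=\varphi'(y_x)$, and so on. Let
\[
 X_s=\sum_x(\varphi_x-\varphi_{x+1})\bar h_x(s),\qquad Y^N_t(\varphi)=(\chi N)^{-1/2}X_{Tt}.
\]
If $\varphi$ has compact support, then $X_s=\sum_x\varphi_x\bu_x(s)$, and we use this formula to define $Y^N_t$ on decaying test functions. We call $F$ \emph{negligible} if $[F]^2=o(N/T)$. In that case $N^{-1/2}\int_0^{Tt}F\,\dd s\to0$ in $L^2$ for all $t$.

\subsection{The corrector}

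From~\eqref{eq:model} and a summation by parts we get
\[
 \dd X_s=\sum_x\big\{\tau^{-1}\varphi'_x\bu_x+(p\varphi_{x-1}-\varphi_x+q\varphi_{x+1})W_x\big\}\dd s+\sum_x(\varphi_x-\varphi_{x+1})\dd B_x .
\]
The first term contains the slow components of $\bu$. We remove it with the corrector
\[
 \Phi(y)=\int_0^\infty\varphi'(y+r)e^{-\tau r/T}P_{\tau r}\bu\,\dd r,\qquad\Phi_x=\Phi(y_x),\qquad\psi_x=\partial_u\Phi_x,\qquad Z_s=\sum_x\Phi_x(u_x).
\]
The function $\Phi(y)$ is centered and smooth in $(y,u)$. An integration by parts in $r$ shows that
\begin{equation}\label{eq:cell}
 \delta\psi_x=-\CL\Phi_x=\tau^{-1}\varphi'_x\bu+e_x,\qquad e_x=\tau^{-1}\partial_y\Phi(y_x)-T^{-1}\Phi_x .
\end{equation}
For a function of one site we have $L\Phi_x(u_x)=\CL\Phi_x+\psi_x\cdot(pW_{x+1}+qW_{x-1})$, and $\partial_s\Phi_x=\tau^{-1}\partial_y\Phi(y_x)$. We thus arrive at the exact identity
\begin{equation}\label{eq:main}
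 \dd(X+Z)=\Big(\frac ZT+\sum_xd_xW_x+p\CN^++q\CN^-\Big)\dd s+\dd M,
\end{equation}
where
\begin{gather*}
 d_x=p(\varphi_{x-1}+E\psi_{x-1})-\varphi_x+q(\varphi_{x+1}+E\psi_{x+1}),\qquad
 \CN^\pm=\sum_x(\psi_x(u_x)-E\psi_x)W_{x\pm1},\\
 \dd M=\sum_x\big(\varphi_x-\varphi_{x+1}+\psi_x(u_x)-\psi_{x+1}(u_{x+1})\big)\dd B_x .
\end{gather*}

\begin{lemma}\label{lem:corrector}
Uniformly in $s$ we have
\begin{gather*}
 \|\Phi_x\|\lesssim C(\tau)^{1/2}\la y_x\ra^{-\alpha/4}e^{-\tau|y_x|/T},\qquad\|e_x\|\lesssim\frac{C(\tau)^{1/2}}{\tau\la y_x\ra},\\
 \|\delta\psi_x\|\lesssim\frac1{\tau\la y_x\ra},\qquad\|\psi_x\|^2\lesssim\frac{C(\tau)}{\tau\la y_x\ra^{1+\alpha/4}} .
\end{gather*}
Moreover, $\|Z\|^2=o(N)$ and $\frac T{\chi N}\sum_x\|\psi_x\|^2\to\kappa\la\varphi',\CJ\varphi'\ra$.
\end{lemma}

\begin{proof}
By~\eqref{eq:C} we have $C(\tau r)/C(\tau)\to r^{-\alpha}$ and
\begin{equation}\label{eq:potter}
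 C(\tau r)\lesssim C(\tau)\,(r^{-(1+\alpha)/2}\vee r^{-\alpha/2}),\qquad r>0 .
\end{equation}
Since $\|P_t\bu\|^2=C(2t)$, this gives the bound for $\Phi_x$. Next,
\[
 \|\partial_y\Phi(y)\|+\|\partial_y^2\Phi(y)\|\lesssim C(\tau)^{1/2}\la y\ra^{-1}.
\]
Indeed, far to the left of the support of $\varphi'$ we can integrate by parts in $r$ and use the spectral bound $\|\partial_r(e^{-\tau r/T}P_{\tau r}\bu)\|\lesssim r^{-1}\|P_{\tau r/2}\bu\|$. Now~\eqref{eq:cell} yields the bounds for $e_x$ and $\delta\psi_x$, as well as
\[
 \|\psi_x\|^2=\la\Phi_x,\delta\psi_x\ra=\frac{\varphi'_x}\tau\int_0^\infty\varphi'(y_x+r)e^{-\tau r/T}C(\tau r)\dd r+\frac{\partial_y\|\Phi\|^2(y_x)}{2\tau}-\frac{\|\Phi_x\|^2}T .
\]
This implies the bound for $\psi_x$. We also get $\|Z\|^2=\sum_x\|\Phi_x\|^2\lesssim N\kappa_N(\tau/T)^{\alpha/2}=o(N)$. Finally we sum the last display over $x$. The first term gives the claimed limit by dominated convergence, and the third term gives $o(N/T)$. The second term is a Riemann sum of a derivative, so it is bounded by $\tau^{-1}\int|\partial_y^2\|\Phi\|^2|\dd y\lesssim C(\tau)/\tau\lesssim1/T$.
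\end{proof}

\subsection{The linear terms}

Applying~\eqref{eq:split} to $\bu$ with a large fixed parameter, we can write $\bu-\chi W=\zeta+\delta\psi$ with $E\psi=0$ and $\|\zeta\|$ as small as we like. So by~\eqref{eq:rep1} and its mirror image,
\begin{equation}\label{eq:BG1}
 \Big[\sum_x(\bu_x-\chi W_x)F_x\Big]^2\le o(T)\sum_x\|F_x\|^2
\end{equation}
whenever each $F_x$ depends only on the sites to the right of $x$, or each only on those to the left.

\begin{lemma}\label{lem:drift}
We have $(\chi N)^{-1/2}\int_0^{Tt}\sum_xd_xW_x\,\dd s-\int_0^tY^N_s(\CG\varphi)\dd s\to0$ in $L^2$.
\end{lemma}

\begin{proof}
By~\eqref{eq:cell} we have $E\psi_x=\la\delta\psi_x,\bu\ra=\gamma\varphi'_x/N+\la e_x,\bu\ra$. So the terms of order $1/N$ in $d_x$ cancel, and
\[
 d_x=\frac{1-2\gamma^2}{2N^2}\varphi''_x+p\la e_{x-1},\bu\ra+q\la e_{x+1},\bu\ra+O(N^{-3}\mathbf 1_{|y_x|\lesssim1}).
\]
Here $\gamma^2T/N^2=\chi^2T/\tau^2\to0$, and
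\[
 \frac T\chi\la e_x,\bu\ra=\kappa_N\int_0^\infty\varphi''(y_x+r)e^{-\tau r/T}\frac{C(\tau r)}{C(\tau)}\dd r-\frac{\la\Phi_x,\bu\ra}\chi .
\]
The integral converges locally uniformly to $\CJ\varphi''(y_x)$ by~\eqref{eq:potter}, and it is $O(\la y_x\ra^{-1})$ by an integration by parts. Together with $\sum_x\|\Phi_x\|^2=o(N)$ this gives $\sum_x|Td_x/\chi-\CG\varphi(y_x)|^2=o(N)$. We may therefore replace $d_xW_x$ by $T^{-1}\CG\varphi(y_x)\chi W_x$, and then $\chi W_x$ by $\bu_x$ using~\eqref{eq:BG1}.
\end{proof}

The quadratic variation of $M$ comes from rare barrier crossings, and it concentrates only after integration in time.

\begin{lemma}\label{lem:QV}
We have $(\chi N)^{-1}\la M\ra_{Tt}\to t\CQ(\varphi)$ in $L^1$.
\end{lemma}

\begin{proof}
We have $\sum_x(E\psi_x)^2\lesssim N/\tau^2=o(N/T)$, so in $\dd\la M\ra/\dd s$ we may center the $\psi_x$ at a cost of $o(N/T)$ in $L^1$. After expanding the square, the mixed terms are sums of orthogonal variables. Since $\|\psi_x\|^2\lesssim1/T$, their norm is $O(N^{1/2}/T)$. Thus
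\[
 \frac{\dd\la M\ra}{\dd s}=\frac{\|\varphi'\|^2}N+2\sum_x\psi_x(u_x)^2+o(N/T)\qquad\text{in }L^1 .
\]
By Lemma~\ref{lem:corrector} it remains to show that $N^{-1}\int_0^{Tt}\sum_x(\psi_x^2-E\psi_x^2)\dd s\to0$.

Let $\Theta_x=(-\Lambda)\vee\Phi_x\wedge\Lambda$, where $\Lambda$ is such a small power of $N$ that $\Lambda^2C(\tau)\to0$ and $\Lambda^2\kappa_NT^{1/2}=o(N)$. Then
\[
 \psi_x^2=\mathbf 1_{|\Phi_x|\ge\Lambda}\psi_x^2+\Theta_x\delta\psi_x-\delta(\Theta_x\psi_x).
\]
The first term is nonnegative and has mean $\la\Phi_x-\Theta_x,\delta\psi_x\ra$. Since $P_t$ is a contraction on $L^n$, we have $\|\Phi_x\|_{L^n}\lesssim_ne^{-\tau|y_x|/T}$ for all $n$. So the sum of these means decays faster than any power of $N$.

For the other two terms it suffices to show that their centered sums satisfy $[\,\cdot\,]^2=o(N^2/T)$. By interpolation $\|\Phi_x\bu\|\to0$ uniformly in $x$, so~\eqref{eq:cell} gives $\sum_x\|\Theta_x\delta\psi_x\|^2=o(N/\tau^2)$. By~\eqref{eq:scales} this settles the second term. For the third one we write
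\[
 \delta(\Theta_x\psi_x)=\nabla_x^*(\Theta_x\psi_x)+\Theta_x\psi_xW_{x+1}.
\]
Lemmas~\ref{lem:basic} and~\ref{lem:spread}(a) then give
\[
 \Big[\sum_x\delta(\Theta_x\psi_x)\Big]^2\lesssim T^{1/2}\Lambda^2\sum_x\|\psi_x\|^2+T\sum_x\big(E[\Theta_x\psi_x]\big)^2 .
\]
(The function $\delta(\Theta_x\psi_x)$ may only be in $L^1$, so we first cut off $\Theta_x\psi_x$ at large $|u|$ and then apply Fatou's lemma.) The first contribution is $O(\Lambda^2\kappa_NT^{1/2}N/T)=o(N^2/T)$. Finally, by~\eqref{eq:PiI} and Lemma~\ref{lem:wells},
\[
 |E[\Theta_x\psi_x]|\le\|\Theta_x\|\|\Pi\psi_x\|+\|\Theta_x'\|\|\CI\psi_x\|\lesssim\|\Phi_x\|\|\delta\psi_x\|+\|\psi_x\|^2\lesssim\frac{C(\tau)^{1/2}}{\tau\la y_x\ra}.
\]
So the second contribution is $O(TNC(\tau)/\tau^2)=o(N^2/T)$.
\end{proof}

\subsection{The nonlinear term}

From now on $Q_m$ is defined with $g_x=\varphi'_x$.

\begin{proposition}[Second order Boltzmann--Gibbs principle]\label{prop:BG2}
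There are numbers $k_N\to m_3/2$ such that $\CN^\pm-k_N\tau^{-1}Q_1$ is negligible.
\end{proposition}

\begin{proof}
For centered $f\in L^2$ and $\psi=\delta^{-1}f$ let $\mathcal Bf=\Pi\psi-E\psi+(E\CI\psi)W$. This function is centered, and $\|\mathcal Bf\|\lesssim\|f\|$ by Lemma~\ref{lem:wells}. From~\eqref{eq:PiI} and~\eqref{eq:cell} we get
\[
 \psi_x-E\psi_x=\delta(\CI\psi_x-E\CI\psi_x)+\mathcal Be_x+\tau^{-1}\varphi'_x\,\mathcal B\bu .
\]
We multiply by $W_{x+1}$, sum over $x$, and estimate $[\,\cdot\,]^2$ for the three terms. By~\eqref{eq:rep2} with $m=1$ and by Lemma~\ref{lem:wells}, the first term contributes at most a constant times
\[
 \varepsilon^2\sum_x\|\psi_x\|^2+(K_\varepsilon^2+(\log T)^2)\sum_x\|\delta\psi_x\|^2\lesssim\varepsilon^2\frac NT+(K_\varepsilon^2+(\log T)^2)\frac N{\tau^2}.
\]
By Lemma~\ref{lem:spread}(a), the second term contributes $T^{1/2}NC(\tau)/\tau^2\lesssim(N/T)T^{1/2}/\tau$. Both terms are negligible by~\eqref{eq:scales}.

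In the third term, $f=\mathcal B\bu$ is a fixed function. It has polynomial growth by the first display in the proof of Lemma~\ref{lem:wells}. Integrating by parts on each cell, we find $\la f,\bu\ra=E[\bu\,\delta^{-1}\bu]=m_3/2$. Write $f=\zeta+\delta\psi$ as in~\eqref{eq:split} and set $k_N=E\psi=\la f-\zeta,\bu\ra\to m_3/2$. Then $f-k_NW=\zeta+\delta(\psi-k_N)$ and $\|\psi\|_\sharp\lesssim1$. We first replace $W_{x+1}$ by $\bW^m_x$, and then we apply Lemma~\ref{lem:spread}(a) to $\zeta$ and~\eqref{eq:rep2} to $\psi-k_N$. For $m\simeq T^{(1-\alpha)/2}$ this gives
\[
 \Big[\sum_x\varphi'_x(f-k_NW)(u_x)W_{x+1}\Big]^2\lesssim N\Big(m+\frac{T\|\zeta\|^2+\|\psi\|^2}m+(\log T)^2\Big)\le NT^{(1-\alpha)/2+o(1)} .
\]
After division by $\tau^2$ this is $o(N/T)$, because $(1+\alpha)(3-\alpha)/2=2-(1-\alpha)^2/2<2$.

The mirror argument replaces $\CN^-$ by $k_N\tau^{-1}\sum_x\varphi'_{x+1}W_xW_{x+1}$. The sum differs from $Q_1$ by $O(N^{-1/2})$ in $L^2$, which after division by $\tau$ is negligible.
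\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\varepsilon\in(0,1]$ choose $m=2^km_0\sim\varepsilon N$ with an even $m_0\simeq\log N$. If $\gamma$ is fixed, we pass from $Q_1$ to $Q_{m_0}$ with~\eqref{eq:Qplain}, and then sum Lemma~\ref{lem:damping} over dyadic scales. By~\eqref{eq:C} the largest scale dominates, since the logarithmic factor only concerns scales below $T^{1/2}\le N^{3/4}$. For fixed $t\le1$ and large $N$ we obtain
\begin{equation}\label{eq:Qimproved}
 [Q_1-Q_m]_{tT}^2\lesssim N/C(\varepsilon N)+\varepsilon T .
\end{equation}
The constant does not depend on $t$ and $\varepsilon$, and it depends on $\varphi$ only through a factor $\|\varphi'\|_{H^1}^2$.

In case (i) we take $\varepsilon=1$ and get $\tau^{-2}[Q_1]^2\lesssim T/N^2=o(N/T)$. In case (iii) we get $\tau^{-2}[Q_1]^2\lesssim T^{1/2}/N^2=o(N/T)$ from~\eqref{eq:Qplain}. So in these two cases $\CN^\pm$ is negligible.

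In the cases (ii) and (iv) let $\CA^{N,m}_t=\chi T^{-1}\int_0^{Tt}Q_m\,\dd s$. By~\eqref{eq:Qimproved} and~\eqref{eq:Qplain} respectively, we have for $|t-s|\le1$
\begin{equation}\label{eq:energyN}
 \limsup_N\|\CA^{N,1}_{s,t}-\CA^{N,m}_{s,t}\|^2\lesssim\varepsilon^{1/2}|t-s|\,\|\varphi'\|_{H^1}^2,\qquad
 \limsup_N\|\CA^{N,m}_{s,t}\|^2\lesssim\frac{|t-s|^2}\varepsilon\|\varphi'\|^2 .
\end{equation}
Two applications of~\eqref{eq:BG1} allow us to replace both factors $W$ in $\CA^{N,m}$ by $\bu/\chi$. The result is the discrete version of $\CA^\varepsilon(\varphi')$, and its integrand can be approximated in $L^2$, uniformly for large $N$, by quadratic polynomials in $Y^N_s$.

Collecting the terms in~\eqref{eq:main}, we have shown that in $L^2$
\begin{equation}\label{eq:discreteMP}
 Y^N_{0,t}(\varphi)=\int_0^tY^N_s(\CG\varphi)\dd s-\lambda\CA^{N,1}_t+(\chi N)^{-1/2}M_{Tt}+o(1).
\end{equation}
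In particular $\limsup_N\|Y^N_{s,t}(\varphi)\|^2\lesssim|t-s|$ for $|t-s|\le1$. At each fixed time $Y^N_t$ converges to a white noise. By a diagonal argument, every subsequence has a further subsequence along which all terms in~\eqref{eq:discreteMP} converge jointly in finite dimensional distributions for all $\varphi\in C_c^\infty$. Time integrals pass to the limit because they are approximated by Riemann sums.

The limit satisfies condition 1 of Definition~\ref{def:energy} by~\eqref{eq:energyN}. It satisfies condition 2 by Lemma~\ref{lem:QV} and the martingale central limit theorem. Condition 3 follows by applying the same arguments to the reversed and reflected process, which is again a stationary solution. Here we use that replacing $f(y)$ by $f(y')$ changes $\CA^\varepsilon(f)$ only by $O(\varepsilon^{1/2})$. Energy solutions are unique by Proposition~\ref{prop:unique} below, so $Y^N$ converges.

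Finally, $H^N_t(y)$ differs from $Y^N_t(\mathbf 1_{(-\infty,y]}-\varphi^R)-Y^N_0(\mathbf 1_{(-\infty,0]}-\varphi^R)$ by $Y^N_{0,t}(\varphi^R)$. By~\eqref{eq:energyN} and~\eqref{eq:discreteMP},
\[
 \limsup_N\|Y^N_{0,t}(\varphi^R)\|^2\lesssim_t\|\CG\varphi^R\|^2+\|(\varphi^R)'\|_{H^1}^2+\CQ(\varphi^R)\lesssim R^{-\alpha}.
\]
This shows that the limit~\eqref{eq:HfromY} exists, that $H^N$ converges to it, and that $H^N_t(y)$ is bounded in $L^2$.
\end{proof}

\section{The limit equation}\label{sec:limit}

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
For the parameters $(\nu,\kappa,\lambda)$ of Assumption (S), energy solutions are unique in law.
\end{proposition}

\begin{proof}
Let $\omega(k)\simeq\nu k^2+\kappa|k|^{1+\alpha}$ be minus the real part of the symbol of $\CG$. On the $L^2$ space of the white noise, let $\CS$ and $\mathfrak L_0$ be the second quantizations of $\omega$ and $\CG$. Let $\mathcal H^{\pm1}$ be the spaces with norms $\|f\|_{\pm1}=\|(1+\CS)^{\pm1/2}f\|$. The symbol of $\CG$ is $O(\omega)$, so $\mathfrak L_0\colon\mathcal H^1\to\mathcal H^{-1}$ is bounded.

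\emph{Step 1: It\^o's formula.} Suppose that $\lambda\ne0$; otherwise all terms with $\CA$ are absent. Combining condition 1 with $\|\CA^\varepsilon_{s,t}\|^2\lesssim|t-s|^2/\varepsilon$, we get for $|t-s|\le1$
\begin{equation}\label{eq:Aholder}
 \|\CA_{s,t}\|\lesssim|t-s|^{2/3},\qquad\|\CA_{s,t}-\CA^\varepsilon_{s,t}\|\lesssim\varepsilon^{1/8}|t-s|^{7/12}.
\end{equation}
So $\CA$ is continuous with zero quadratic variation, and $\|Y_{s,t}(\varphi)\|\lesssim|t-s|^{1/2}$. Let $f=F(Y(\varphi_1),\dots,Y(\varphi_n))$ be a cylinder function, with $F,\varphi_i\in C_c^\infty$. By It\^o's formula for Dirichlet processes,
\[
 f(Y_t)-f(Y_0)-\int_0^t\mathfrak L_0f(Y_s)\dd s+\lambda\sum_i\int_0^t\partial_iF\,\dd\CA(\varphi_i')
\]
is a martingale with variance $2t\la f,\CS f\ra$. The last integrals are Young integrals for the product $L^2\times L^2\to L^1$. By~\eqref{eq:Aholder} they are the $L^1$ limits of the same integrals against $\CA^\varepsilon$. If we add the formula for the reversed process, these terms cancel, and so does the antisymmetric part of $\mathfrak L_0$. Thus $\|\int_0^t\CS f(Y_s)\dd s\|^2\lesssim t\|f\|_1^2$. Cylinder functions form a core for $\CS$, so
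\begin{equation}\label{eq:energy}
 \Big\|\int_0^tg(Y_s)\dd s\Big\|^2\lesssim(t+t^2)\|g\|_{-1}^2,
\end{equation}
and we use this to define the integral for all $g\in\mathcal H^{-1}$.

\emph{Step 2: The generator.} Let $a_y$ be the annihilation operators and $G_+=-\lambda\int(a_y^*)^2\partial_ya_y\,\dd y$. If $f$ and $g$ are in the chaoses of order $n\ge1$ and $n+1$, then in Fourier variables
\[
 |\la g,G_+f\ra|\lesssim\iint|k+k'|\,\|\hat a_k\hat a_{k'}g\|\,\|\hat a_{k+k'}f\|\,\dd k\,\dd k' .
\]
When $\lambda\ne0$ we have $\omega(k)\simeq|k|^{3/2}$ or $\omega(k)\simeq k^2$. In both cases
\[
 k^2\int\frac{\dd k'}{n^{-1}+\omega(k')+\omega(k-k')}\lesssim n^{1/2}\omega(k).
\]
Moreover, $\iint(n^{-1}+\omega(k)+\omega(k'))\|\hat a_k\hat a_{k'}g\|^2\lesssim n\|g\|_1^2$. So the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:sector}
 |\la g,G_+f\ra|\lesssim n^{3/4}\|f\|_1\|g\|_1 .
\end{equation}
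Now expand the Wick square in $\CA^\varepsilon$ in creation and annihilation operators. For a cylinder function $f$, the integrand of $-\lambda\sum_i\int\partial_iF\,\dd\CA^\varepsilon(\varphi_i')$ splits into three parts. The part with two creation operators converges to $G_+f$ in $\mathcal H^{-1}$, by the above estimate and dominated convergence. The other two parts converge in $L^2$, to $-2\lambda\int a_y^*a_y\partial_ya_yf\,\dd y=-G_+^*f$ and to $-\frac\lambda3\int\partial_y(a_y^3)f\,\dd y=0$. So with $\mathfrak L=\mathfrak L_0+G_+-G_+^*$, the process $f(Y_t)-\int_0^t\mathfrak Lf(Y_s)\dd s$ is a martingale.

\emph{Step 3: The resolvent.} Let $\beta>0$. We claim that the image of the cylinder functions under $\beta-\mathfrak L$ is dense in $\mathcal H^{-1}$. Suppose that $g\in\mathcal H^1$, with chaos components $g_n$, annihilates this image. By~\eqref{eq:sector} and approximation, we then have $\la g,(\beta-\mathfrak L)f\ra=0$ for $f=\sum_nw_ng_n$, where $w_n=(1-n/R)_+$. Therefore
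\[
 \sum_nw_n\la g_n,(\beta+\CS)g_n\ra=\sum_n(w_n-w_{n+1})\la g_{n+1},G_+g_n\ra\lesssim R^{-1/4}\|g\|_1^2 .
\]
Letting $R\to\infty$ we get $g=0$, which proves the claim.

Given $g\in L^2$, choose cylinder functions $f_j$ with $(\beta-\mathfrak L)f_j\to g$ in $\mathcal H^{-1}$. Since $\la f,(\beta-\mathfrak L)f\ra\gtrsim_\beta\|f\|_1^2$, the $f_j$ converge in $L^2$ to a limit $R_\beta g$, which does not depend on $Y$. The martingale property and~\eqref{eq:energy} give
\[
 \E\Big[\int_0^\infty e^{-\beta t}g(Y_{s+t})\dd t\,\Big|\,(Y_r)_{r\le s}\Big]=R_\beta g(Y_s).
\]
By the uniqueness of Laplace transforms and induction on the number of times, this determines the finite dimensional distributions of $Y$.
\end{proof}

\subsection{Properties of the limits}

\begin{proof}[Proof of Corollary~\ref{cor:gauss}]
For $\lambda=0$ the energy solution is the stationary Ornstein--Uhlenbeck process. It is Gaussian with $\E[Y_t(\varphi)Y_s(\psi)]=\E\la\varphi(\cdot+S_{t-s}),\psi\ra$, so that
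\[
 \E|Y_t(\varphi)-Y_s(\psi)|^2=\E\|\varphi(\cdot+S_{t-s})-\psi\|^2 .
\]
We insert the test functions from~\eqref{eq:HfromY} and use that $\E\|\varphi^R(\cdot+S_t)-\varphi^R\|^2\lesssim\E[|S_t|\wedge(S_t^2/R)]\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:line}]
The scale invariance follows by replacing $N$ with $a^2N$ in Theorem~\ref{thm:main}. From condition 2 of Definition~\ref{def:energy} and from~\eqref{eq:Aholder} we get, for $\varphi,\psi\in C_c^\infty$ and $t\to0$,
\begin{equation}\label{eq:short}
 \E[Y_{0,t}(\varphi)^2]=2\kappa t\la\varphi',\CJ\varphi'\ra+o(t),\qquad\E[Y_t(\varphi)Y_0(\psi)^2]=-2\lambda t\int\varphi'\psi^2+o(t).
\end{equation}
For the second identity, note that $s\mapsto Y_s(\psi)^2$ is H\"older continuous in $L^2$ of every order below $1/2$, by interpolation with Gaussian moments. So $Y_0(\psi)^2\CA_t(\varphi')$ differs by $o(t)$ in $L^1$ from the Young integral $\int_0^tY_s(\psi)^2\dd\CA_s(\varphi')$, whose mean is $2t\int\varphi'\psi^2$. The linear drift contributes $o(t)$ because $\E[Y_0(\CG\varphi)Y_0(\psi)^2]=0$.

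For the derivative of the stationary KPZ fixed point, the two-point function at time $t$ is a multiple of the density of $t^{2/3}X$, where $X$ has finite variance~\cite{PS,BFP}. In a frame moving with speed $v'$, the first expectation in~\eqref{eq:short} would therefore be a multiple of $\E\|\varphi(\cdot+t^{2/3}X+v't)-\varphi\|^2=O(t^{4/3})$. Since $\kappa>0$, the field $H$ is not a KPZ fixed point. By~\eqref{eq:short} it is not Gaussian if $m_3\neq0$, and its law up to a linear change of time determines the ratio $\lambda/\kappa=-m_3/(2K_0\sqrt\gamma)$.

The upper bound on the variance is the $L^2$ boundedness of $H^N_1(0)$. If $H_1(0)$ vanished almost surely, then by scale and translation invariance $Y$ would be constant in time, contradicting~\eqref{eq:short}. Since $H_1^N(0)$ is centered, the lower bound follows from Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
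Let $\alpha>1/3$. By~\eqref{eq:energy}, the process $\CA$ does not change if we regularize the square by convolution instead. So $Y$ is an energy solution of $\partial_tY=\nu\partial^2Y+\lambda\partial Y^2+\partial\xi$ in the sense of~\cite{GP18}. By Theorem~2.4 of that paper, such a solution equals $(\nu/\lambda)\partial\log\mathcal Z$, where $\mathcal Z$ solves the multiplicative stochastic heat equation.

Let $\alpha<1/3$ and $T=N^2$, and suppose that $H^N$ converges to a field that is continuous in probability. Let $\varrho_N(t)=\|Y^N_{0,t}(\mathbf 1_{(0,1]})\|$. The fourth moments are bounded, so $\varrho_N$ converges pointwise and boundedly to a function that vanishes continuously at $0$. By stationarity, $\varrho_N(r)\le\varrho_N(t)+\varrho_N(t+r)+o(1)$, uniformly in $r$ and $t$. Averaging over $t$ in a small interval, we see that $\varrho_N(r_N)\to0$ whenever $r_N\to0$. For $r_N=\chi\tau/(N^2C(\tau))$ this contradicts case (iii) of Corollary~\ref{cor:gauss}.
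\end{proof}

\appendix
\section{Proof of an auxiliary result}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
For $\beta>0$ we have
\[
 \mathcal E_\beta(f):=\beta\la f,(\beta-\CL)^{-1}f\ra=\min_\psi\big\{\|f-\delta\psi\|^2+\beta\|\psi\|^2\big\}.
\]
Indeed, equality holds for $\psi=((\beta-\CL)^{-1}f)'$, and the Cauchy--Schwarz inequality shows that this choice is optimal. We use $\eta=\mu([u,\infty))\in(0,1)$ as a coordinate and set $r=\psi e^{-U}$. Then $\delta\psi=\dd r/\dd\eta$, and
\begin{equation}\label{eq:var}
 \mathcal E_\beta(f)=\min_r\Big\{\int_0^1(f-r')^2\dd\eta+\beta\int_0^1r^2\dd\Sigma\Big\},
\end{equation}
where $\Sigma$ is the image of $e^U\dd u$. Let $\sigma(\eta)=\Sigma([\eta,1/2])$. Summing~\eqref{eq:laplace} over the cells, we find as $\eta\to0$
\[
 \bu(\eta)\sim\frac{\log(1/\eta)}{1-\theta},\qquad\eta\,\sigma(\eta)\sim K_3\,\eta^{-1/\alpha}\big(\log(1/\eta)\big)^{-1-(b+1/2)/\alpha}.
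\]
Near $\eta=1$ the analogous statements hold with $\alpha'=(1+\theta)/(2c)>\alpha$. For $\beta\to0$ choose $\varepsilon\to0$ with $\beta\varepsilon\sigma(\varepsilon)=1$. Then
\[
 \varepsilon\sim K_4\,\beta^\alpha\big(\log(1/\beta)\big)^{-\alpha-b-1/2}.
\]

Let $f$ be centered and of polynomial growth. Let $w$ be a Lipschitz function on $\R_+$ that vanishes near $0$ and equals $1$ near $\infty$. In~\eqref{eq:var} we take
\[
 r(\eta)=w\Big(\frac\eta\varepsilon\Big)\,w\Big(\frac{1-\eta}{\varepsilon^{1+\iota}}\Big)\int_0^\eta f .
\]
The interval $[1/2,1]$ contributes at most $\varepsilon^{1+\iota-o(1)}+\beta\varepsilon^{-(1+\iota)(1/\alpha'-1)_+-o(1)}$. Since $\beta=\varepsilon^{1/\alpha+o(1)}$ and $\alpha<1\wedge\alpha'$, this is $o(\varepsilon)$ for small $\iota>0$. The interval $[0,1/2]$ contributes at most $\varepsilon^{1-o(1)}$. With $\beta=1/T$ we obtain~\eqref{eq:split}.

Now let $f=\bu$. We substitute $\eta=\varepsilon\xi$ and $r(\eta)=\varepsilon\bu(\varepsilon)\tilde r(\xi)$, and divide~\eqref{eq:var} by $\varepsilon\bu(\varepsilon)^2$. The function $\bu(\varepsilon\xi)/\bu(\varepsilon)$ tends to $1$ locally uniformly on $(0,\infty)$, and the measure $\beta\varepsilon\Sigma(\varepsilon\,\dd\xi)$ tends vaguely to $(1+1/\alpha)\xi^{-2-1/\alpha}\dd\xi$. So for the above choice of $r$ the rescaled functional converges to the value at $\tilde r=\xi w(\xi)$ of
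\[
 \mathfrak I(\tilde r)=\int_0^\infty(1-\tilde r')^2\dd\xi+\Big(1+\frac1\alpha\Big)\int_0^\infty\tilde r^2\xi^{-2-1/\alpha}\dd\xi .
\]
Here large $\xi$ are controlled by Karamata's theorem, since $1/\alpha>1$. If $\mathfrak I(\tilde r)<\infty$, then $\tilde r=o(\xi^{1/2})$ at $0$ and $\tilde r-\xi=o(\xi^{1/2})$ at $\infty$. Cutting off these functions and mollifying, we see that the functions $\xi w(\xi)$ suffice to approach $\inf\mathfrak I$. Thus
\[
 \limsup_{\beta\to0}\frac{\mathcal E_\beta(\bu)}{\varepsilon\bu(\varepsilon)^2}\le\inf\mathfrak I<\infty .
\]
Conversely, the rescaled minimizers are bounded in $H^1_{\mathrm{loc}}(0,\infty)$. So along subsequences they converge weakly and locally uniformly, and lower semicontinuity gives the matching lower bound. The contribution of the interval $[1,2]$ already shows that $\inf\mathfrak I>0$. Altogether,
\[
 \beta\int_0^\infty e^{-\beta t}C(t)\dd t=\mathcal E_\beta(\bu)\sim K_5\,\beta^\alpha\big(\log(1/\beta)\big)^{3/2-\alpha-b}.
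\]
Since $C$ is decreasing, \eqref{eq:C} follows from Karamata's Tauberian theorem and the monotone density theorem~\cite{BGT}.
\end{proof}

\end{document}
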